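\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ee}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\FD}{\mathfrak F}
\newcommand{\db}{\bar\partial}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{adef}{Definition}
\numberwithin{equation}{section}

\title{Bounded density of states for Dirac operators\\ periodic under a Fuchsian group}
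\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thomas proved in 1973 that periodic Schr\"odinger operators on Euclidean space have purely absolutely continuous spectrum, and this was later extended to Dirac operators. On the hyperbolic plane the group of periods is not commutative, and the Floquet theory behind these results does not apply. In this paper we solve the hyperbolic problem for Dirac operators, allowing any Fuchsian group of the first kind, any periodic conformal metric comparable to the hyperbolic one, and any bounded periodic electric potential. We prove that the density of states is bounded on every bounded set of energies. The spectrum is therefore purely absolutely continuous and, in contrast with the Euclidean case, there are no van Hove singularities. The proof uses operator-valued Poincar\'e series and an operator form of the M\"obius invariance of the Willmore energy.
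\end{abstract}

\section{Introduction}

Let $\HH$ be the upper half plane, with coordinate $z=x+iy$ and measure $d\mu=y^{-2}dx\,dy$. Throughout, $\G$ is a discrete subgroup of $\SL_2(\R)$ for which $X:=\G\backslash\HH$ has finite area, and $\FD$ is a fundamental domain. We call a function on $\HH$ \emph{periodic} if it is $\G$-invariant. For example, if $\Delta$ is the discriminant cusp form then $y^{12}|\Delta(z)|^2$ is bounded and periodic for $\SL_2(\Z)$. An elliptic operator with periodic coefficients may be studied on $X$, as in the theory of automorphic forms, or on all of $\HH$, where it describes a particle in a hyperbolic crystal. We are concerned with the second problem.

The Euclidean theory is surveyed in \cite{Kuc16}. Its basic result, going back to Thomas \cite{Tho73}, is that the spectrum is purely absolutely continuous. For Dirac operators in the plane this was proved by Danilov \cite{Dan99} and by Birman and Suslina \cite{BiS99}. These proofs decompose the operator over the characters of the period lattice and show that the resulting analytic band functions are not constant. Band functions still have critical points, and in dimension two their saddle points make the density of states infinite \cite{VH53}.

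For a noncommutative group of periods there is no such finite dimensional family of characters that accounts for the spectrum. The study of this case was taken up by Kobayashi, Ono and Sunada \cite{KOS89}. Sunada \cite{Sun92} and Br\"uning and Sunada \cite{BrS92} used group $C^*$-algebras to show that, for suitable cocompact groups, the spectrum is a locally finite union of closed intervals. See \cite{MM99} for Fuchsian groups. These theorems allow an interval to reduce to a point, and they leave the spectral type undetermined.

More is known for graphs. Periodic Jacobi matrices on trees have no singular continuous spectrum \cite{ABS20}. Recently Bordenave \cite{Bor26} obtained a logarithmic modulus of continuity for spectral measures on a class of graphs that includes the standard Cayley graphs of surface groups, and Nachmias \cite{Nac26} showed that regular hyperbolic tilings have no square summable eigenfunctions. Becker and Oltman \cite{BO26} found absolutely continuous spectrum for Anderson models on a hyperbolic lattice. We have not found in the literature a proof of absolute continuity for Dirac operators on $\HH$ with general periodic coefficients. We give one here, in a quantitative form and with cusps allowed.

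\subsection{Definitions}

Fix real, measurable, periodic functions $w$ and $V$ such that $w>0$ and $w$, $1/w$, $V$ are bounded. Write $\partial=(\partial_x-i\partial_y)/2$ and $\db=(\partial_x+i\partial_y)/2$. Let $\cH$ be the Hilbert space of functions $\psi=(\psi_1,\psi_2):\HH\to\C^2$ with inner product
\[
\ip{\psi}{\phi}:=\int_\HH(\psi_1\overline{\phi_1}+\psi_2\overline{\phi_2})\,\frac wy\,dx\,dy.
\]

\begin{adef}
The \emph{Dirac operator with conformal factor $w$ and electric potential $V$} is
\begin{equation}\label{defH}
H:=w^{-1}D+V,\qquad D\psi:=2y\,(\partial\psi_2,\,-\db\psi_1),
\end{equation}
with domain $\{\psi\in\cH \mid D\psi\in\cH\}$.
\end{adef}

For smooth $w$, the operator $w^{-1}D$ is the spin Dirac operator of the metric $w^2y^{-2}|dz|^2$, with spinors written as $(\psi_1\,dz^{1/2},\psi_2\,d\bar z^{1/2})$. The Dirac operator of a complete manifold is essentially self-adjoint on compactly supported smooth spinors \cite{Che73}. Applying this with $w=1$, and then multiplying by $w^{-1}$ and changing the weight, shows that $H$ is self-adjoint. Let $P_S$ be its spectral projection for the Borel set $S\subset\R$.

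\begin{adef}
The \emph{density of states measure} of $H$ is
\[
\cN(S):=\mu(\FD)^{-1}\,\hs{P_S1_\FD}^2,
\]
where $1_\FD$ is multiplication by the indicator function of $\FD$ and $\hs{\cdot}$ is the Hilbert--Schmidt norm.
\end{adef}

\subsection{Main results}

\begin{theorem}\label{main}
For each $E_0>0$ there is a constant $C$ such that
\begin{equation}\label{lip}
\cN(I)\leqslant C\,|I|\qquad\text{for every interval } I\subset[-E_0,E_0].
\end{equation}
The constant depends only on $\G$, $E_0$ and the bounds for $w$, $1/w$ and $V$. In particular the spectrum of $H$ is purely absolutely continuous.
\end{theorem}

No energies are excluded, and the coefficients need not be small, smooth or symmetric under a reflection. The power of $|I|$ in \eqref{lip} is best possible, as we see in Subsection \ref{examples}. The theorem has the following geometric and dynamical consequences.

\begin{cor}\label{geom}
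Take any smooth Riemannian metric on a closed oriented surface of genus at least two. The Dirac operator of the universal cover has purely absolutely continuous spectrum and locally bounded density of states.
\end{cor}

\begin{cor}\label{decay}
Let $\Omega\subset\HH$ be compact and $E_0>0$. There is a constant $C$ such that, for all $\psi$ in the range of $P_{[-E_0,E_0]}$,
\[
\int_{-\infty}^\infty\|1_\Omega\,e^{-itH}\psi\|^2\,dt\leqslant C\|\psi\|^2.
\]
\end{cor}

The proof is organized as follows. In Section \ref{secforms} we attach to $P_I$ an $\cH$-valued automorphic form of weight one. Its current is an operator-valued form of weight two. In Section \ref{secpoin} we compute the holomorphic projection of the current and find that it has norm $O(|I|)$. If \eqref{lip} failed, the current would therefore be close to the derivative of an equivariant operator-valued function $B$. In Section \ref{secwill} we bound the average number of eigenvalues of $B$ above the size of the error, and deduce that the mass of $P_I$ must lie on a set of small area. Section \ref{seccusp} shows that this mass cannot escape into the cusps, and Section \ref{secend} completes the proof.

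Several of the ingredients have earlier forms. Commutators with bounded operators are a classical means of proving absolute continuity \cite{Put67}, and are used for free variables in \cite{CS16}. For a single solution of the Dirac equation, $B$ is the surface in $\R^3$ given by the Weierstrass representation. Inverting $B$ is then the Moutard transformation of Yu, Liu and Wang \cite{YLW02}, which Taimanov \cite{Tai15} identified with inversion of the surface. Our identity \eqref{will} is an operator version of the M\"obius invariance of the Willmore energy, and of the related monotonicity formula in \cite{Sim93}. That this energy limits the dimension of a space of solutions is the theme of the Pl\"ucker formula in \cite{FLPP01}. We prove the identities we need directly.

\section{Spectral projections and their automorphic forms}\label{secforms}

\subsection{Symmetries}

For $\g\in\SL_2(\R)$ with bottom row $(c,d)$ put $j(\g,z):=cz+d$, and define $U_\g$ by
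\[
(U_\g^{-1}\psi)(z):=\Bigl(j(\g,z)^{-1}\psi_1(\g z),\ \overline{j(\g,z)}^{\,-1}\psi_2(\g z)\Bigr).
\]
These maps commute with $D$. For $\g\in\G$ they give a unitary representation on $\cH$ that commutes with $H$. Hence $\hs{P_S1_{\g\FD}}$ is independent of $\g\in\G$. It follows that
\begin{equation}\label{faith}
\cN(S)=0\quad\Longrightarrow\quad P_S=0,
\end{equation}
and that $\cN$ does not change when $\G$ is replaced by a subgroup of finite index. By Selberg's lemma we may therefore assume from now on that $\G$ is torsion-free.

The second symmetry is time reversal,
\[
T\psi:=(-\overline{\psi_2},\ \overline{\psi_1}).
\]
It is antiunitary with $T^2=-1$, and it commutes with $H$ and with each $U_\g$. Note that $T\psi$ is orthogonal to $\psi$, since $\ip{T\psi}{\psi}=\overline{\ip{T^2\psi}{T\psi}}=-\ip{T\psi}{\psi}$.

\subsection{The forms $a$ and $b$}

Fix an interval $I\subset[-E_0,E_0]$ of positive length, with midpoint $E$. Write $P:=P_I$ and $A:=HP$. Unless indicated otherwise, implied constants depend only on the data listed in Theorem \ref{main}, and never on $I$. The symbol $\|\cdot\|$ means the norm of a vector or the operator norm of an operator. We use Sobolev spaces of functions with values in a Hilbert space. Such functions are absolutely continuous on almost every horizontal and vertical line, and the usual product and chain rules hold.

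Let $\psi\in P\cH$. The relation $D\psi=w(H-V)\psi$ and the interior estimates for $\db$ show that $\psi$ and $H\psi$ are locally in $W^{1,2}\subset L^4$. So $\psi$ is locally in $W^{1,4}$, and is continuous. The same estimates give
\begin{equation}\label{ell}
y|\psi(z)|^2\ll\sum_{n=0}^2\|1_{\Omega_z}H^n\psi\|^2,
\end{equation}
where $\Omega_z$ is the hyperbolic disc of radius $1$ about $z$. This is uniform in $z$, because we may move $z$ to $i$ by an element of $\SL_2(\R)$ without changing the bounds for $w$ and $V$. Hence there are unique vectors $a(z),b(z)\in P\cH$ with
\begin{equation}\label{defab}
(P\psi)_1(z)=\ip{\psi}{b(z)},\qquad (P\psi)_2(z)=\ip{\psi}{a(z)}\qquad(\psi\in\cH).
\end{equation}
The two symmetries imply, for $\g\in\G$,
\begin{equation}\label{sym}
a(\g z)=j(\g,z)U_\g a(z),\qquad b(\g z)=\overline{j(\g,z)}U_\g b(z),\qquad Tb=a,\qquad Ta=-b.
\end{equation}
Thus $\rho(z):=y\|a(z)\|^2=y\|b(z)\|^2$ is periodic. Put
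\begin{equation}\label{Ndelta}
N:=\int_X\rho\,d\mu,\qquad \delta:=\sqrt{|I|N}.
\end{equation}
Since $\mu(\FD)\cN(I)=2\int_X\rho w\,d\mu$, the bound \eqref{lip} is equivalent to $N\ll\delta$. We may assume that $N>0$.

\begin{lemma}\label{local}
We have $\rho\ll1$ on $X$, so that $N,\delta\ll1$. For each compact $\Omega\subset X$,
\begin{equation}\label{locsup}
\sup_\Omega\rho\ll_\Omega N.
\end{equation}
The functions $a$ and $b$ are locally in $W^{1,2}$ and satisfy
\begin{equation}\label{dirac}
2y\,\db a=w(z)\bigl(A-V(z)\bigr)b,\qquad 2y\,\partial b=-w(z)\bigl(A-V(z)\bigr)a,
\end{equation}
where $w(z)$ and $V(z)$ act as scalars.
\end{lemma}

\begin{proof}
The right side of \eqref{ell} is $\ll\|\psi\|^2$, which gives $\rho\ll1$. Let $\{\phi_n\}$ be an orthonormal basis of $P\cH$. Summing \eqref{ell} over this basis and using $\|A\|\leqslant E_0$, we find
\[
\rho(z)\ll\hs{1_{\Omega_z}P}^2\ll\int_{\Omega_z}\rho\,d\mu,
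\]
and \eqref{locsup} follows. Summing the interior $W^{1,2}$ estimate in the same way shows that the series $a=\sum_n\overline{(\phi_n)_2}\,\phi_n$ and $b=\sum_n\overline{(\phi_n)_1}\,\phi_n$ converge locally in $W^{1,2}$. Finally, insert \eqref{defab} in $D\psi=w(H-V)\psi$ to obtain \eqref{dirac}.
\end{proof}

Let $q:=w(E-V)/2$, a bounded real periodic function. As $\|(H-E)P\|\leqslant|I|/2$, we may write \eqref{dirac} as
\begin{equation}\label{dirac2}
y\,\db a=qb+r_1,\qquad y\,\partial b=-qa+r_2,\qquad \|r_1\|,\ \|r_2\|\ll|I|\,\|a\|.
\end{equation}

\section{Operator-valued Poincar\'e series}\label{secpoin}

\subsection{Unfolding}

Let $\cE$ be the Hilbert space of Hilbert--Schmidt operators on $\cH$. For $k=0,2$ let $L^2_k$ be the space of measurable $F:\HH\to\cE$ such that
\[
F(\g z)=j(\g,z)^k\,U_\g F(z)U_\g^{-1}\quad(\g\in\G),\qquad
\|F\|_X^2:=\int_Xy^k\hs F^2\,d\mu<\infty.
\]
Let $W$ consist of those $F\in L^2_0$ that are locally in $W^{1,2}$ and for which
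\[
|\nabla F|^2:=2y^2\bigl(\hs{\partial F}^2+\hs{\db F}^2\bigr)
\]
is integrable over $X$. Then $\partial$ maps $W$ into $L^2_2$.

For $F\in L^2_k$ set $f(z):=F(z)1_\FD$. We have
\begin{equation}\label{piece}
j(\g,z)^{-k}U_\g^{-1}f(\g z)U_\g=F(z)1_{\g^{-1}\FD},
\end{equation}
and the subspaces $\cE1_{\g\FD}$ give an orthogonal decomposition of $\cE$. Therefore $F\mapsto f$ is an isometry from $L^2_k$ onto $L^2(\HH,y^kd\mu;\cE1_\FD)$. Its inverse is the Poincar\'e series
\[
F(z)=\sum_{\g\in\G}j(\g,z)^{-k}U_\g^{-1}f(\g z)U_\g,
\]
which converges because its terms are orthogonal. We refer to $F\mapsto f$ as unfolding. It commutes with differentiation and identifies $W$ with the first Sobolev space of the hyperbolic plane, with values in $\cE1_\FD$. Compactly supported smooth functions are dense in that space. In particular, integration by parts gives $\int_X|\nabla F|^2d\mu=4\|\partial F\|_X^2$.

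\begin{lemma}\label{cheeger}
For all $F\in W$,
\begin{equation}\label{poin}
\int_X\hs F^2\,d\mu\leqslant4\int_X|\nabla F|^2\,d\mu,\qquad
\int_X\hs F\,d\mu\leqslant2\int_X|\nabla F|\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
For compactly supported smooth $f$, and hence for the unfolding of any $F\in W$,
\[
\int_\HH\hs f^2\,\frac{dx\,dy}{y^2}=\int_\HH\partial_y\hs f^2\,\frac{dx\,dy}y\leqslant2\int_\HH\hs f\,|\nabla f|\,d\mu.
\]
Write the last integral as a sum over the translates of $\FD$. Then \eqref{piece} and Cauchy's inequality in $\g$ show
\begin{equation}\label{mixed}
\int_X\hs F^2\,d\mu\leqslant2\int_X\hs F\,|\nabla F|\,d\mu.
\end{equation}
The first inequality follows. For the second, apply \eqref{mixed} to $G=(\tau^2+\hs F^2)^{-1/4}F$ with $\tau>0$. We have $|\nabla G|\leqslant(\tau^2+\hs F^2)^{-1/4}|\nabla F|$, so that $\hs G|\nabla G|\leqslant|\nabla F|$. Now let $\tau\to0$.
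\end{proof}

By Lemma \ref{cheeger}, $\partial W$ is closed in $L^2_2$. Unfolding shows that its orthogonal complement consists of the holomorphic elements of $L^2_2$. After unfolding, the projection onto this complement is the Bergman projection of $\HH$, whose kernel is $-\pi^{-1}(z-\bar\zeta)^{-2}$.

\subsection{The holomorphic projection of the current}

For vectors $a,b$ let $ab^*$ be the operator $\psi\mapsto\ip\psi ba$. We define the \emph{current} by
\[
\Phi(z):=a(z)b(z)^*.
\]
Then $y\hs\Phi=\rho$, and $\Phi\in L^2_2$ by \eqref{sym}. So we may write
\begin{equation}\label{hodge}
\Phi=\partial B_0+h
\end{equation}
with $B_0\in W$ and $h\in L^2_2$ holomorphic.

\begin{prop}\label{holo}
For $z\in\HH$ let $g_z$ be multiplication by the function $\zeta\mapsto(z-\bar\zeta)^{-1}$. Then
\begin{equation}\label{comm}
h(z)=\frac1{2\pi}\,P(Hg_z-g_zH)P.
\end{equation}
Consequently $y\|h(z)\|\leqslant|I|/(2\pi)$ and $\|h\|_X\leqslant\delta$.
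\end{prop}

\begin{proof}
The function $g_z$ is bounded by $1/y$ and has bounded hyperbolic gradient, so it preserves the domain of $H$. It is antiholomorphic, with $\db g_z=(z-\bar\zeta)^{-2}$. Writing $\zeta=\xi+i\eta$, we obtain from \eqref{defH} and \eqref{defab}
\[
\ip{(Hg_z-g_zH)P\psi}{P\phi}
=-2\int_\HH\frac{(P\psi)_1\overline{(P\phi)_2}}{(z-\bar\zeta)^2}\,d\xi\,d\eta
=-2\int_\HH\frac{\ip{\Phi(\zeta)\psi}\phi}{(z-\bar\zeta)^2}\,d\xi\,d\eta.
\]
If $\psi$ is supported in $\FD$ then the right side equals $2\pi\ip{h(z)\psi}\phi$, by our description of the projection. The same holds with any $\g\FD$ as the fundamental domain. Such $\psi$ span a dense subspace, and \eqref{comm} follows.

We may replace $H$ by $H-E$ in \eqref{comm}, which gives the pointwise bound. Since $h$ is the orthogonal projection of $\Phi$, and $\Phi$ has rank at most one,
\[
\|h\|_X^2=\int_Xy^2\ip a{hb}\,d\mu\leqslant\int_Xy\|h\|\,\rho\,d\mu\leqslant|I|N.\qedhere
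\]
\end{proof}

\subsection{A primitive for the current}

\begin{prop}\label{prim}
There exist $B\in W$ and $e\in L^2_2$ such that
\begin{equation}\label{Beq}
B^*=B,\qquad TBT^{-1}=-B,\qquad \partial B=ab^*+e,\qquad \db B=ba^*+e^*.
\end{equation}
With $\kappa:=y\hs e$ they satisfy
\begin{equation}\label{Bbd}
\int_X\kappa^2\,d\mu\ll\delta^2,\qquad\int_X\hs B\,d\mu\ll N+\delta.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{dirac2},
\[
y\,\db\Phi=q(bb^*-aa^*)+r_1b^*+ar_2^*,
\]
and the first term on the right is self-adjoint. Put $B_1:=(B_0-B_0^*)/2\in W$. From \eqref{hodge} we have $\db\partial B_1=(\db\Phi-(\db\Phi)^*)/2$, so that $y^2\hs{\db\partial B_1}\ll|I|\rho$. Unfold, integrate by parts against $B_1$, and use $\rho^2\ll\rho$ and \eqref{poin}. This gives
\[
\|\partial B_1\|_X^2\ll|I|\sqrt N\,\|B_1\|_X\ll|I|\sqrt N\,\|\partial B_1\|_X.
\]
Hence $\|\partial B_1\|_X\ll\delta$. By Proposition \ref{holo}, the self-adjoint function $B_2:=B_0-B_1$ satisfies $\partial B_2=ab^*+e_2$ with $\|e_2\|_X\ll\delta$.

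Since $T$ is antilinear and $T(ba^*)T^{-1}=(Tb)(Ta)^*=-ab^*$, we have
\[
\partial(TB_2T^{-1})=T(\db B_2)T^{-1}=-ab^*+Te_2^*T^{-1}.
\]
So $B:=(B_2-TB_2T^{-1})/2$ and $e:=(e_2-Te_2^*T^{-1})/2$ satisfy \eqref{Beq} and the first bound in \eqref{Bbd}. The second bound follows from \eqref{poin}, because $|\nabla B|\leqslant2(\rho+\kappa)$.
\end{proof}

\section{The resolvent of the primitive}\label{secwill}

For $\ee>0$ define
\[
R:=(B-i\ee)^{-1},\qquad M:=y\ip{Ra}a,\qquad m_\ee:=\im M=\ee y\|Ra\|^2.
\]
Also let
\[
n_\ee:=\hs{BR}^2=\sum_\beta\frac{\beta^2}{\beta^2+\ee^2},
\]
where $\beta$ runs over the eigenvalues of $B(z)$ with multiplicity. The functions $M$, $m_\ee$ and $n_\ee$ are periodic, and $|M|\leqslant\rho/\ee$. By \eqref{Beq} we have $TRT^{-1}=-R$. Since $b=-Ta$ and $R$ is normal, it follows that
\begin{equation}\label{kram}
y\ip{Rb}b=-\overline M,\qquad\|Ra\|=\|R^*a\|=\|Rb\|=\|R^*b\|.
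\end{equation}

\subsection{The Willmore identity}

\begin{prop}\label{energy}
Uniformly for $\ee\geqslant\delta$ we have
\begin{equation}\label{en}
\int_Xm_\ee^2\,d\mu\ll1,\qquad\int_Xn_\ee\,d\mu\ll1,\qquad
\int_X\sqrt{n_\ee}\,d\mu\ll\int_Xm_\ee\,d\mu+\frac\delta\ee.
\end{equation}
\end{prop}

\begin{proof}
The scalar function $\alpha:=\ip{Ra}b$ transforms with weight two, so that $\alpha\,dz$ is a $1$-form on $X$. The resolvent identity gives $\db R=-R(ba^*+e^*)R$, and hence
\[
\db\alpha=\ip{R\,\db a}b+\ip{Ra}{\partial b}-\ip{Ra}a\ip{Rb}b-\ip{e^*Ra}{R^*b}.
\]
After multiplication by $y^2$, the main parts of the first three terms are $-q\overline M$, $-qM$ and $|M|^2$, by \eqref{dirac2} and \eqref{kram}. Therefore
\begin{equation}\label{will}
y^2\,\db\alpha=|M-q|^2-q^2+O\Bigl(\frac{|I|\rho}\ee+\frac{\kappa\,m_\ee}\ee\Bigr).
\end{equation}
The right side is integrable over $X$, and $y|\alpha|\leqslant\rho/\ee$ is bounded. We may cut off the cusps at height $Y$ with a function whose hyperbolic gradient has integral $O(1/Y)$. Letting $Y\to\infty$ in Stokes' theorem, we find $\int_Xy^2\db\alpha\,d\mu=0$.

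As $q$ is real we have $m_\ee\leqslant|M-q|$. With \eqref{Ndelta} and \eqref{Bbd} this shows
\[
\int_Xm_\ee^2\,d\mu\leqslant\int_Xq^2\,d\mu+O\biggl(\frac{\delta^2}\ee+\frac\delta\ee\Bigl(\int_Xm_\ee^2\,d\mu\Bigr)^{1/2}\biggr).
\]
The left side is finite, $\delta\leqslant\ee$ and $\delta\ll1$. The first bound in \eqref{en} follows.

Next consider $F:=BR=1+i\ee R$, which belongs to $W$. We have
\[
\partial F=-i\ee R(ab^*+e)R,\qquad\db F=-i\ee R(ba^*+e^*)R.
\]
By \eqref{kram}, $|\nabla F|\leqslant2(m_\ee+\kappa/\ee)$. The two inequalities in \eqref{poin} now give the remaining bounds.
\end{proof}

\subsection{A gap between the eigenvalues}

\begin{prop}\label{small}
For each integer $L\geqslant2$ there is a measurable set $Z\subset X$ such that
\[
\mu(Z)\ll\frac1L,\qquad\int_{X\setminus Z}\rho\,d\mu\ll L^{2L^2}\delta,
\]
with implied constants independent of $L$.
\end{prop}

\begin{proof}
For $1\leqslant\nu\leqslant L^2$ let $Z_\nu$ be the set of $z\in X$ at which $B(z)$ has an eigenvalue $\beta$ with $\delta L^{2\nu-2}<|\beta|<\delta L^{2\nu}$. These ranges are disjoint, and each such eigenvalue contributes at least $1/2$ to $n_\delta$. By \eqref{en} we have $\sum_\nu\mu(Z_\nu)\ll1$. Choose $\nu$ with $\mu(Z_\nu)\ll L^{-2}$ and put $\ee:=\delta L^{2\nu-1}$.

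If $|\beta|\leqslant\ee/L$ or $|\beta|\geqslant L\ee$ then
\[
\frac\ee{\beta^2+\ee^2}\leqslant\frac2L\left(\frac{\ee/L}{\beta^2+(\ee/L)^2}+\frac{L\ee}{\beta^2+(L\ee)^2}\right).
\]
By the spectral theorem, $m_\ee\leqslant2(m_{\ee/L}+m_{L\ee})/L$ outside $Z_\nu$. Since $\ee/L\geqslant\delta$, the first bound in \eqref{en} applies at all three scales. Using Cauchy's inequality on $Z_\nu$, we obtain
\[
\int_Xm_\ee\,d\mu\ll\mu(Z_\nu)^{1/2}+\frac1L\ll\frac1L.
\]
The third bound in \eqref{en} then shows that $\int_X\sqrt{n_\ee}\,d\mu\ll1/L$.

Let $Z$ be the set where $\|B\|>\ee$. On $Z$ we have $n_\ee>1/2$, so $\mu(Z)\ll1/L$. Outside $Z$ we have $m_\ee\geqslant\rho/(2\ee)$. Hence $\int_{X\setminus Z}\rho\,d\mu\ll\ee\leqslant L^{2L^2}\delta$.
\end{proof}

When $X$ is compact, Proposition \ref{small} and \eqref{locsup} already give Theorem \ref{main}. The next section is needed only if there are cusps.

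\section{Fourier expansions at the cusps}\label{seccusp}

Fix a cusp. After conjugating $\G$ by a scaling matrix, we may suppose that it is $\infty$ and that its stabilizer is generated by $z\mapsto z+1$. The region $0\leqslant x<1$, $y>1$ then embeds in $X$. Our aim is the following bound.

\begin{prop}\label{cusp}
There is a constant $Y_0$, independent of $I$, such that for $Y\geqslant Y_0$
\[
\int_Y^\infty\!\!\int_0^1\rho\,\frac{dx\,dy}{y^2}\ll(N+\delta)\,Y^{-1/8}.
\]
\end{prop}

\subsection{Growth of the Fourier coefficients}

Let $(U\psi)(z):=\psi(z-1)$. This unitary operator on $\cH$ has no eigenvalues and commutes with $H$ and $T$. We have $a(z+1)=Ua(z)$ and $b(z+1)=Ub(z)$. Write $U=e^{i\Theta}$, with $\Theta$ self-adjoint and $\|\Theta\|\leqslant\pi$. Then $T\Theta T^{-1}=-\Theta$.

Consider the Hilbert space of functions $v:\R\to\cH^2$ with $v(x+1)=Uv(x)$ and $\|v\|^2:=\int_0^1\|v(x)\|^2dx<\infty$. Each has an orthogonal Fourier expansion
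\[
v(x)=\sum_{n\in\Z}e^{i(\Theta+2\pi n)x}\,\hat v(n),\qquad\hat v(n)\in\cH^2.
\]
Let $v^\perp$ be the sum of the terms with $n\neq0$. The self-adjoint operator $\Lambda:=\operatorname{diag}(-i\partial_x,i\partial_x)$ acts on the two components of $\hat v(n)$ by $\pm(\Theta+2\pi n)$.

Let $u(y)$ be the element $x\mapsto(a(x+iy),b(x+iy))$ of this space. Then
\begin{equation}\label{unorm}
\|u(y)\|^2=\frac2y\int_0^1\rho(x+iy)\,dx,
\end{equation}
which tends to zero as $y\to\infty$. The equations \eqref{dirac} become
\begin{equation}\label{ode}
u'=-\Lambda u-\frac iy\,Q(y)u,\qquad Q:=w(z)\bigl(A-V(z)\bigr)\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
Here $Q(y)$ is self-adjoint, and $\|Q(y)\|\leqslant C_0$ for some $C_0\geqslant1$ independent of $I$.

For $\nu\geqslant0$ put $\theta_\nu:=2^{-\nu}\pi$, and let $\Pi_\nu$ be the spectral projection for $\theta_\nu/2<|\Theta|\leqslant\theta_\nu$. These projections sum to the identity. They commute with $\Lambda$ and $Q$, so that $u_\nu:=\Pi_\nu u$ also solves \eqref{ode}.

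\begin{lemma}\label{grow}
Set $s_0:=8C_0^2e^{8C_0}$. Uniformly for $\nu\geqslant0$ and $y\geqslant s\geqslant s_0$,
\[
\|u_\nu(y)\|^2\ll e^{-\theta_\nu(y-s)/2}\|u_\nu(s)\|^2,\qquad
\int_s^\infty\|u_\nu^\perp(t)\|^2\,dt\ll\|u_\nu(s)\|^2.
\]
\end{lemma}

\begin{proof}
Write $v=u_\nu$ and $\theta=\theta_\nu$, and put
\[
f:=\|v\|^2,\qquad J:=\ip{\sgn(\Lambda)v}v,\qquad\cD:=\ip{|\Lambda|v}v.
\]
Define $J^\perp$ and $\cD^\perp$ in the same way from $v^\perp$. Then $|J|,|J^\perp|\leqslant f$, while $\cD\geqslant\theta f/2$ and $\cD^\perp\geqslant\pi\|v^\perp\|^2$. Since $Q$ is self-adjoint, \eqref{ode} gives $f'=-2\ip{\Lambda v}v$. Hence
\begin{equation}\label{fprime}
|f'|\leqslant2\cD\leqslant2\theta f+2\cD^\perp.
\end{equation}

For $y\geqslant y_1:=\max(s,4C_0/\theta)$ we have $J'\leqslant-2\cD+2C_0f/y\leqslant-\cD$. As $f$ and $J$ vanish at infinity, this shows that $f(y)\leqslant2\int_y^\infty\cD\leqslant2J(y)$. It also shows that $J'\leqslant-\theta J/2$. Therefore
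\begin{equation}\label{far}
f(y)\leqslant2e^{-\theta(y-y_1)/2}f(y_1)\qquad(y\geqslant y_1).
\end{equation}

At all heights,
\[
(J^\perp)'\leqslant-2\cD^\perp+2C_0\|v\|\,\|v^\perp\|/y\leqslant-\cD^\perp+C_0^2f/y^2.
\]
With $f^*:=\sup_{y\geqslant s}f(y)<\infty$, it follows that
\begin{equation}\label{perp}
\int_s^\infty\cD^\perp\,dy\leqslant f(s)+C_0^2f^*/s.
\end{equation}
Apply Gr\"onwall's inequality to \eqref{fprime} on $[s,y_1]$, where $\theta(y_1-s)\leqslant4C_0$, and use \eqref{far} beyond $y_1$. We obtain
\[
f^*\leqslant2e^{8C_0}\bigl(3f(s)+2C_0^2f^*/s\bigr).
\]
Since $s\geqslant s_0$ this implies $f^*\ll f(s)$. The lemma now follows from \eqref{far} and \eqref{perp}.
\end{proof}

\subsection{The flux through a horocycle}

Lemma \ref{grow} gives no decay for frequencies near zero. To treat them we compare the flux through a long horocyclic segment with the values of $B$ at its ends.

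\begin{proof}[Proof of Proposition \ref{cusp}]
Let $y$ be large and choose $\nu$ with $4^\nu\leqslant y<4^{\nu+1}$. Put
\[
\Pi:=\sum_{\nu'\geqslant\nu}\Pi_{\nu'},\qquad v:=\Pi u,\qquad\ell:=2^{\nu-6},\qquad t:=2^{\nu/2}.
\]
We may assume that $\nu\geqslant6$ and $s_0\leqslant t\leqslant y/2$. By \eqref{locsup} we have $\|u(s_0)\|^2\ll N$. So Lemma \ref{grow} shows
\begin{equation}\label{high}
\|(1-\Pi)u(y)\|^2\ll Ne^{-\sqrt y},\qquad\int_{s_0}^\infty\|v^\perp(s)\|^2\,ds\ll N.
\end{equation}

Fix a height $s$ and let $(a_0,b_0)$ be the zeroth Fourier coefficient of $v(s)$. Since $T$ commutes with $\Pi$ and $e^{i\Theta x}$, we have $a_0=Tb_0$. Thus $a_0$ and $b_0$ are orthogonal and of equal length, and
\[
\|a_0b_0^*+b_0a_0^*\|=\|a_0\|^2,\qquad\|v\|^2=2\|a_0\|^2+\|v^\perp\|^2.
\]
Take $x_0\in[0,1]$ and note that $(\ell+1)\theta_\nu<1/10$. On the segment $x_0\leqslant x\leqslant x_0+\ell$, the root mean squares of $\|\Pi a-a_0\|$ and $\|\Pi b-b_0\|$ are therefore at most $\lambda:=\|a_0\|/10+\|v^\perp\|$. It follows that
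\begin{equation}\label{lower}
\left\|\frac1\ell\int_{x_0}^{x_0+\ell}\Pi(ab^*+ba^*)\Pi\,dx\right\|
\geqslant\|a_0\|^2-4\|a_0\|\lambda-2\lambda^2
\geqslant\frac{\|a_0\|^2}4-17\|v^\perp\|^2.
\end{equation}
On the other hand $ab^*+ba^*=\partial_xB-e-e^*$ by \eqref{Beq}, and both $\|B\|$ and $\|e\|$ have period $1$ in $x$. For almost every $s$, the left side of \eqref{lower} is then at most
\[
\frac2\ell\|B(x_0+is)\|+2\int_0^1\|e(x+is)\|\,dx.
\]
Averaging over $x_0$ gives
\[
\|v(s)\|^2\ll\|v^\perp(s)\|^2+\frac1\ell\int_0^1\|B(x+is)\|\,dx+\frac1s\int_0^1\kappa(x+is)\,dx.
\]

Now average over $t\leqslant s\leqslant2t$. The corresponding part of $X$ has area $1/(2t)$. From \eqref{high}, \eqref{Bbd} and Cauchy's inequality we find an $s\in[t,2t]$ with
\[
\|v(s)\|^2\ll\frac Nt+\frac t\ell(N+\delta)+\frac\delta{\sqrt t}\ll(N+\delta)\,2^{-\nu/4}.
\]
Lemma \ref{grow} gives $\|v(y)\|\ll\|v(s)\|$. With \eqref{high} we conclude that $\|u(y)\|^2\ll(N+\delta)y^{-1/8}$. By \eqref{unorm}, the integral in the proposition equals $\frac12\int_Y^\infty\|u(y)\|^2\,dy/y$, and the result follows.
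\end{proof}

\section{The density of states}\label{secend}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X_Y$ be the compact set obtained by removing from $X$ the part of each cusp above height $Y$. Take $Z$ from Proposition \ref{small}. The surface $X$ is covered by $X\setminus Z$, $Z\cap X_Y$ and $X\setminus X_Y$. Applying Proposition \ref{small}, the bound \eqref{locsup} and Proposition \ref{cusp} to these sets respectively, we have
\[
N\leqslant C_1L^{2L^2}\delta+\frac{C(Y)}L\,N+C_1Y^{-1/8}(N+\delta).
\]
Here $C_1$ is independent of $I$, $L$ and $Y$, and $C(Y)$ is independent of $I$ and $L$. Choose $Y$ so that $C_1Y^{-1/8}\leqslant1/4$, and then $L$ so that $C(Y)/L\leqslant1/4$. This gives $N\ll\delta=\sqrt{|I|N}$, and hence $N\ll|I|$.

We have proved \eqref{lip} for intervals of positive length, and the case of a point follows. As $E_0$ is arbitrary, $\cN(S)=0$ for every Borel set $S$ of Lebesgue measure zero. By \eqref{faith} we then have $P_S=0$, so the spectrum is purely absolutely continuous.
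\end{proof}

\begin{proof}[Proof of Corollary \ref{geom}]
By uniformization, the universal cover is $\HH$ with a metric $w^2y^{-2}|dz|^2$, where $w$ is smooth, positive and periodic for a cocompact $\G$. Apply Theorem \ref{main} with $V=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{decay}]
A theorem of Kato \cite{Kat66} states that if $G$ is bounded and $\|GP_I\|^2\leqslant C|I|$ for all bounded intervals $I$, then $\int_\R\|Ge^{-itH}\psi\|^2dt\leqslant2\pi C\|\psi\|^2$. Take $G=1_\Omega P_{[-E_0,E_0]}$. For $I\subset[-E_0,E_0]$ we have
\[
\|GP_I\|^2\leqslant\hs{1_\Omega P_I}^2\ll\int_\Omega\rho\,d\mu\ll_\Omega|I|,
\]
and a general interval may be replaced by its intersection with $[-E_0,E_0]$.
\end{proof}

\subsection{Examples}\label{examples}

For $w=1$ and $V=0$ the spectral resolution of $H$ is explicit \cite{CH96}, and
\[
d\cN(E)=\frac{E\coth(\pi E)}{2\pi}\,dE.
\]
This density is positive and unbounded. So the power of $|I|$ in \eqref{lip} cannot be raised, and the constant must depend on $E_0$.

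For $\G=\SL_2(\Z)$, Theorem \ref{main} applies to $D+c\,y^{12}|\Delta(z)|^2$ for every real $c$. It applies equally to potentials with jumps, or with no limit at the cusp.

Finally, the statement does not extend to all periodic operators of Dirac type. For an integer $k\geqslant2$, form a self-adjoint operator from the Maass lowering operator in weight $k$ and its adjoint. This is a Dirac operator with a constant magnetic field. Its kernel contains the holomorphic functions that are square integrable for $y^k\,d\mu$, such as $(z+i)^{-k}$, so zero is an eigenvalue. The magnetic field destroys the symmetry $T$, which through \eqref{kram} is the source of the square in \eqref{will}. Our argument likewise does not cover Schr\"odinger operators, whose time reversal symmetry has square $+1$.

\end{document}
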